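\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\tM}{\tilde M}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}

\title[Sobolev gradient trajectories of the Willmore energy]{Global existence and convergence for a Sobolev gradient flow of the Willmore energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
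We study the gradient flow of the Willmore energy with respect to a reparametrisation invariant $H^2$-metric on closed immersed surfaces. Although the metric is of critical order, we prove that the flow exists smoothly for all time, whatever the genus, the codimension and the initial energy. In $\R^3$ we prove that every trajectory with initial energy at most $8\pi$ converges to a Willmore surface. This holds in every genus, with no symmetry assumption and no correction by reparametrisations or M\"obius transformations. The constant $8\pi$ is optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is a Sobolev gradient flow for the Willmore energy of immersions $f:\Sigma\to\R^n$:
\[
\W(f):=\frac14\int_\Sigma|H|^2\,d\mu .
\]
Here $n\ge3$, $\Sigma$ is a closed connected surface, $H$ is the mean curvature vector and $\mu$ is the area measure. The critical points of $\W$ are the Willmore surfaces. A basic aim is to deform a given surface into one of them by steepest descent.

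For the bending energy of curves this aim has been achieved. Langer and Singer \cite{LS} used a Sobolev gradient flow of tangent indicatrices, and Dziuk, Kuwert and Sch\"atzle \cite{DKS} proved global existence and subconvergence for the $L^2$-gradient flow with a length penalty. Okabe and Schrader \cite{OS} showed that for the $H^2(ds)$-metric every trajectory is global and converges to an elastica, with no need to adjust its parametrisation or position. Their proof combines a \L ojasiewicz--Simon inequality with the completeness of the metric \cite{Bru}, which rests on the imbedding $H^2\subset C^1$ in dimension one.

For surfaces most attention has gone to the $L^2$-gradient flow, starting with Simonett \cite{Sit} and Kuwert and Sch\"atzle \cite{KS01,KS02}. In $\R^3$ this flow exists globally and converges if $\W\le8\pi$ and the initial surface is a sphere \cite{KS04} or a torus of revolution \cite{DMSS}. It also converges from data close to a local minimiser \cite{CFS}. Just above $8\pi$ it can become singular \cite{Bla,MS}. These results give neither global existence for general data nor convergence for general surfaces of positive genus.

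Sobolev gradients of order two are used in numerical work on $\W$, see e.g.\ \cite{Eck,Sch}. Schumacher \cite{Sch} proved that such a flow is well defined for short time on $W^{2,p}$-immersions with $p>2$, and explained why the energy space $H^2$ is not suitable. Indeed $H^2\not\subset C^1$ in dimension two, so the energy identity does not control the quantity needed to keep the surface immersed.

We consider the Cauchy problem
\begin{equation}\label{GF}\tag{GF}
\begin{cases}\partial_tf=-\grad\W_f,\\ f(\cdot,0)=f_0,\end{cases}
\end{equation}
where the gradient is taken with respect to
\begin{equation}\label{metric}
\ip{v,w}_{H^2(d\mu),f}:=\int_\Sigma\ip{\nabla^2v,\nabla^2w}\,d\mu+\ip{\bar v,\bar w},\qquad v,w:\Sigma\to\R^n .
\end{equation}
Here $\nabla^2$ is the Hessian of the induced metric and $\bar v$ is the mean of $v$ with respect to $\mu$. The first term is the two-dimensional version of the leading term of the $H^2(ds)$-metric, and like $\W$ it is scale invariant. The second term only fixes translations. Our main result is the following.

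\begin{theorem}\label{main}
Let $f_0:\Sigma\to\R^n$ be a smooth immersion of a closed connected surface.
\begin{enumerate}
\item[(i)] Problem \eqref{GF} has a unique smooth solution, and it exists for all $t\in[0,\infty)$.
\item[(ii)] If $n=3$ and $\W(f_0)\le8\pi$, then for some $p>2$ the maps $f(t)$ converge in $W^{2,p}(\Sigma,\R^3)$ as $t\to\infty$. The limit is an immersion which parametrises a smooth Willmore surface.
\end{enumerate}
\end{theorem}

In particular the convergence holds in $H^2$ and in $C^1$, so no handle is lost in the limit. Part (ii) fails if $8\pi$ is replaced by a larger number (Remark \ref{sharp}). We know of no earlier result in the literature which gives either (i) or (ii), in this generality, for a gradient flow of $\W$.

Both parts are proved by following the scale invariant quantities
\begin{equation}\label{ells}
\ell:=\log\Bigl(\mu(\Sigma)\int_\Sigma|\nabla H|^2+|A|^4\,d\mu\Bigr),\qquad
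\eta:=\norm{\grad\W_f}_{H^2(d\mu)},\qquad s:=\eta\sqrt\ell,
\end{equation}
where $A$ is the second fundamental form. Our substitute for completeness is a Poincar\'e type inequality whose constant depends only on $\int|A|^2d\mu$, however thin the necks of the surface are (Proposition \ref{osc}). As in the argument of Brezis and Gallou\"et \cite{BG} for the Schr\"odinger equation, it limits the failure of $H^2\subset C^1$ to a factor $\sqrt\ell$. This leads to
\begin{equation}\label{key}
\frac{d\ell}{dt}\le C_\beta(s^\beta+s^2)\qquad\text{for every }\beta\in(0,1),
\end{equation}
and (i) follows from $\int\eta^2dt\le\W(f_0)$.

The obstacle to (ii) is the M\"obius group. It preserves $\W$ but not the metric, and it can shrink all the handles to a point at no cost in energy. A gradient inequality near a fixed Willmore surface, as in \cite{Si83,CFS}, is therefore not enough. We prove an inequality $|\W-\W_\infty|\le Cs^{1+\gamma}$ which survives this degeneration (Theorem \ref{LSthm}). It loses a factor $\sqrt\ell$ in the gradient, and \eqref{key} can absorb exactly this loss.

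The use of a weighted gradient is in the spirit of Cerami \cite{Ce}. Gradient inequalities in the presence of bubbling were obtained for other functionals in \cite{To,MRS}. Necks of exact Willmore surfaces, and the role of their residues, are analysed in \cite{BR,LR}. Our neck estimate is based instead on the hole-filling method, which Simon \cite{Si93} applied to $\W$.

The paper is organised as follows. Section \ref{s2} defines the gradient and describes its symmetries. Section \ref{s3} proves global existence. Section \ref{s4} proves the gradient inequality, and Section \ref{s5} deduces convergence. Two standard estimates are placed in the appendix.

\section{Formulation}\label{s2}

\subsection{The first variation}
Let $g$ be the induced metric, $\Gamma$ its Christoffel symbols and $K$ its Gauss curvature. The Levi-Civita connection $\nabla$ acts componentwise on $\R^n$-valued tensors; we never use the normal connection. Thus $A=\nabla^2f$, $H=\Delta f$ and $|K|\le\frac12|A|^2$. We write $\norm{\cdot}_p$ for $L^p$-norms and put
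\[
a:=\mu(\Sigma),\qquad Z:=\int_\Sigma|\nabla H|^2+|A|^4\,d\mu .
\]
Since $\W\ge4\pi$ we have $\norm A_2^2\ge8\pi$, so $\ell=\log(aZ)\ge\log\norm A_2^4>1$ and $s\ge\eta$. By Gauss--Bonnet, $\norm A_2^2=4\W-4\pi\chi(\Sigma)$. In Sections \ref{s2} and \ref{s3}, constants depend only on $n$, on an upper bound for $\norm A_2$, and on the exponents involved.

Simon's monotonicity identity \cite[Section 1]{Si93} gives, for every ball $B_r(x)\subset\R^n$,
\begin{equation}\label{mono}
\frac{\mu(f^{-1}B_r(x))}{r^2}\le\frac{\W(f)}4+\frac1{2r^2}\int_{f^{-1}B_r(x)}|f-x||H|\,d\mu ,
\end{equation}
and consequently
\begin{equation}\label{area}
\mu(f^{-1}B_r(x))\le Cr^2 .
\end{equation}

For a variation with $\partial_tf=u$ we have
\begin{equation}\label{var}
\begin{gathered}
\partial_tg_{ij}=\ip{\partial_iu,\partial_jf}+\ip{\partial_if,\partial_ju},\qquad
\partial_t\Gamma_{ij}^k=g^{kl}\bigl(\ip{\nabla^2_{ij}u,\partial_lf}+\ip{A_{ij},\partial_lu}\bigr),\\
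\partial_tA_{ij}=(\nabla^2_{ij}u)^\perp-g^{kl}\ip{A_{ij},\partial_lu}\partial_kf .
\end{gathered}
\end{equation}
Hence
\begin{equation}\label{dW}
d\W_f(u)=\int_\Sigma\tfrac12\ip{H,\Delta u}+\ip{Q,\nabla u}\,d\mu,\qquad
Q_j:=\tfrac14|H|^2\partial_jf-g^{ik}\ip{H,A_{ij}}\partial_kf .
\end{equation}
No integration by parts has been used here. The integrand therefore vanishes on any open set where $u$ is an infinitesimal rigid motion.

\subsection{The $H^2(d\mu)$-gradient}
Let $\I^3$ be the set of immersions in $H^3(\Sigma,\R^n)$. It is open because $H^3\subset C^1$.

\begin{lemma}\label{gradient}
For $f\in\I^3$ there is a unique $\grad\W_f\in H^3$ such that $\ip{\grad\W_f,u}_{H^2(d\mu)}=d\W_f(u)$ for all $u\in H^3$. The map $\grad\W:\I^3\to H^3$ is smooth.
\end{lemma}

\begin{proof}
Define $P_f:H^3\to H^{-1}$ by
\[
(P_fv)(u):=-\int_\Sigma\ip{\nabla\Delta v+K\nabla v,\nabla u}\,d\mu+\ip{\bar v,\bar u},
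\]
where $K\in L^2$ is given by the Gauss equation. By Bochner's formula and approximation, $(P_fv)(u)=\ip{v,u}_{H^2(d\mu)}$ for $u\in H^3$. In particular $P_f$ is injective.

Since $g\in H^2$, the coefficients of $\Delta$ satisfy $g^{ij}\in W^{1,q}$ and $\Gamma\in H^1\subset L^q$ for all $q<\infty$. By elliptic regularity, $1-\Delta$ is an isomorphism $H^3\to H^1$ and $H^1\to H^{-1}$. The difference $P_f-(1-\Delta)^2$ is compact, because $H^3$ imbeds compactly in $H^2\cap C^1$. Thus $P_f$ has index zero and is an isomorphism.

By \eqref{dW}, $d\W_f(u)=\int\ip{Q-\frac12\nabla H,\nabla u}d\mu$, so $d\W_f\in H^{-1}$. Both $P_f$ and $d\W_f$ depend smoothly on $f$, since $H^2$ is an algebra and the products $H^2\times H^1\to H^1$ and $H^1\times H^1\to L^2$ are continuous. Hence $\grad\W_f=P_f^{-1}d\W_f$ is smooth in $f$.
\end{proof}

Testing with constants shows that $v=-\grad\W_f$ has mean zero. Therefore
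\begin{equation}\label{dual}
\eta=\norm{\nabla^2v}_2,\qquad |d\W_f(u)|\le\eta\norm{\nabla^2u}_2,
\end{equation}
and for all $u\in H^1$
\begin{equation}\label{graddef}
\int_\Sigma\ip{\nabla\Delta v+K\nabla v+\tfrac12\nabla H-Q,\nabla u}\,d\mu=0 .
\end{equation}

\subsection{Symmetries}
By \eqref{graddef} and $\bar v=0$, the gradient is equivariant under diffeomorphisms of $\Sigma$ and under isometries and dilations of $\R^n$. So these transformations map solutions of \eqref{GF} to solutions, with no change of time, and they preserve $\eta$, $\ell$ and $s$. The inversion $I(x)=x/|x|^2$ preserves $\W$ but not $\eta$. For it we have the following estimate.

\begin{lemma}\label{inversion}
Let $f:\Sigma\to\R^3\setminus\{0\}$ be a smooth immersion and $\tilde f=I\circ f$. Let $u$ be a smooth field with $u=\omega\times\tilde f$ outside a closed set $V\subset\Sigma$, where $\omega\in\R^3$. Then
\[
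|d\W_{\tilde f}(u)|\le C\eta(f)\Bigl(|\omega|+\Bigl\||\nabla^2u|+\frac{|\nabla u|}{|x|}+\frac{|u|}{|x|^2}+\frac{|A||u|}{|x|}\Bigr\|_{L^2(V)}\Bigr),
\]
where $x=\tilde f$ and the norm is computed on $\tilde f$.
\end{lemma}

\begin{proof}
We have $d\W_{\tilde f}(u)=d\W_f(w)$ with $w=DI(\tilde f)u$, and we apply \eqref{dual}. Outside $V$ we have $w=\omega\times f$, whose Hessian has $L^2$-norm at most $C|\omega|$. On $V$ we use $|D^kI|\le C|x|^{-1-k}$. The metric of $f$ is $|x|^{-4}$ times that of $\tilde f$, so the two connections differ by $O(1/|x|)$. Hence the $f$-Hessian of $w$, measured on $\tilde f$, is at most $C|x|^{-2}$ times the function inside the norm. Measuring its square and the area element on $f$ instead contributes the factor $|x|^8|x|^{-4}$, which cancels this weight.
\end{proof}

\section{Existence and uniqueness}\label{s3}

\begin{proposition}\label{short}
For $f_0\in\I^3$, problem \eqref{GF} has a unique maximal solution $f\in C^1([0,T),\I^3)$. If $f_0$ is smooth, then $f$ is smooth on $\Sigma\times[0,T)$.
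\end{proposition}

\begin{proof}
Lemma \ref{gradient} and the Picard--Lindel\"of theorem give the solution, and show that it depends smoothly on $(t,f_0)$. For regularity we use the argument of Ebin and Marsden \cite{EM}. Given $q\in\Sigma$, choose a smooth family of diffeomorphisms $\phi_\tau$, with $\tau\in\R^2$ small, such that $\tau\mapsto\phi_\tau(q)$ is a chart at $q$. The map $\tau\mapsto f_0\circ\phi_\tau$ is smooth into $H^3$. By equivariance so is $(t,\tau)\mapsto f(t)\circ\phi_\tau$. Now evaluate at $q$.
\end{proof}

From now on all immersions are smooth unless stated otherwise. Along the flow
\begin{equation}\label{energy}
\frac d{dt}\W=-\eta^2,\qquad\text{so}\qquad\int_0^T\eta^2\,dt\le\W(f_0),
\end{equation}
and $\norm A_2$ is bounded. The next lemma is a weak form of Simon's graphical decomposition \cite{Si93}, for which there is a short direct proof.

\begin{lemma}\label{discs}
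There is $\eps\in(0,1)$, depending only on the bound for $\norm A_2$, with the following property. If $\int_{f^{-1}B_{2r}(x)}|A|^2d\mu\le\eps$, then for some $\rho\in(r,2r)$ every component of $f^{-1}(\bar B_\rho(x))$ is a closed disc.
\end{lemma}

\begin{proof}
Let $x=0$ and $d=|f|$. By the coarea formula and \eqref{area}, $d$ has a regular value $\rho\in(r,2r)$ with $\int_{\{d=\rho\}}|A|/|\nabla d|\le C\sqrt\eps$. Let $\Omega$ be a component of $\{d\le\rho\}$. It has nonempty boundary since $\eps<8\pi$. If $\tau$ is the unit tangent of $\partial\Omega$, the geodesic curvature is
\[
k_g=\frac{1+\ip{A(\tau,\tau),f}}{\rho|\nabla d|}\ge-\frac{|A|}{|\nabla d|}.
\]
Fenchel's theorem gives $\int_{\partial\Omega}(|k_g|+|A|)\ge2\pi$. Since $|\nabla d|\le1$, we obtain $\int_{\partial\Omega}k_g\ge2\pi-C\sqrt\eps$. For small $\eps$ the Gauss--Bonnet theorem gives $\chi(\Omega)>0$, so $\Omega$ is a disc.
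\end{proof}

\begin{proposition}\label{osc}
Every $\psi\in C^\infty(\Sigma)$ satisfies
\[
\osc_\Sigma\psi\le C\sup_{x\in\R^n}\int_\Sigma\frac{|\nabla\psi|}{|f-x|}\,d\mu .
\]
\end{proposition}

\begin{proof}
Let $q_+$ and $q_-$ be a maximum point and a minimum point of $\psi$. Put
\[
m:=|A|^2\mu+\delta_{q_+}+\delta_{q_-},\qquad w(q):=\int_\Sigma\frac{dm(q')}{|f(q)-f(q')|}.
\]
We claim that $\int_{\{\psi=c\}}w\ge\eps/3$ for each regular value $c\in(\min\psi,\max\psi)$.

Let $\gamma$ be a component of $\{\psi=c\}$, let $r$ be its length, and fix $x\in f(\gamma)$. If $m(f^{-1}B_{2r}(x))>\eps$, then $w\ge\eps/(3r)$ on $\gamma$ and the claim holds. Otherwise Lemma \ref{discs} shows that $\gamma$ bounds a disc in $f^{-1}B_{2r}(x)$. This disc contains neither $q_+$ nor $q_-$, because $\eps<1$. If the second case occurred for every component, a transversal path from $q_-$ to $q_+$ would cross each component an even number of times. This contradicts $\psi(q_-)<c<\psi(q_+)$, and the claim is proved.

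By Sard's theorem and the coarea formula, $\frac\eps3\osc\psi\le\int w|\nabla\psi|\,d\mu$. Fubini's theorem and $m(\Sigma)=\norm A_2^2+2$ finish the proof.
\end{proof}

By \eqref{area}, $\int|f-x|^{-1}d\mu\le C\sqrt a$. In particular
\begin{equation}\label{lip}
\osc_\Sigma\psi\le C\sqrt a\,\norm{\nabla\psi}_\infty .
\end{equation}

\begin{proposition}\label{apriori}
Let $\beta\in(0,1)$, $p=2/\beta$ and $v=-\grad\W_f$. If $f$ is scaled so that $Z=1$, then
\begin{gather}
\norm A_p+\norm{\nabla A}_2\le C,\label{ap1}\\
\norm{\nabla v}_\infty+\norm{\nabla^2v}_p\le C(s^\beta+s),\qquad\norm{\nabla^3v}_2\le C(1+s).\label{ap2}
\end{gather}
Moreover, \eqref{key} holds along every solution of \eqref{GF}.
\end{proposition}

\begin{proof}
Lemma \ref{comm} applied to $f$ gives $\norm{\nabla A}_2\le C$. Lemma \ref{GN} then bounds $\norm A_q$ for each $q\in[2,\infty)$, which proves \eqref{ap1}.

Put $\sigma=\norm{\nabla v}_\infty$. Testing \eqref{graddef} with $u=\Delta v$ gives
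\begin{equation}\label{test}
\norm{\nabla\Delta v}_2^2+\frac12\int\ip{\nabla H,\nabla\Delta v}\,d\mu=\int\ip{Q-K\nabla v,\nabla\Delta v}\,d\mu .
\end{equation}
Thus $\norm{\nabla\Delta v}_2\le C(1+\sigma)$. By Lemmas \ref{comm} and \ref{GN},
\[
\norm{\nabla^3v}_2^2\le C(1+\sigma)^2+C\norm{\nabla^2v}_4^2\le C(1+\sigma)^2+C\eta(\norm{\nabla^3v}_2+\eta).
\]
Using Lemma \ref{GN} once more, we obtain
\begin{equation}\label{v3}
\norm{\nabla^3v}_2\le C(1+\sigma+\eta),\qquad\norm{\nabla^2v}_p\le C\eta^\beta(1+\sigma+\eta)^{1-\beta}.
\end{equation}

Each component $v^i$ has a critical point. Apply Proposition \ref{osc} to $(|\nabla v^i|^2+\tau^2)^{1/2}$ and let $\tau\to0$. We split the resulting integral at $|f-x|=1$. By \eqref{area} and $a=e^\ell$,
\[
\int_{\{|f-x|>1\}}|f-x|^{-2}d\mu\le C\ell,\qquad\int_{\{|f-x|\le1\}}|f-x|^{-p/(p-1)}d\mu\le C .
\]
Hence $\sigma\le C\eta\sqrt\ell+C\norm{\nabla^2v}_p$. Together with \eqref{v3} and Young's inequality this gives \eqref{ap2}.

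By scale invariance it suffices to prove \eqref{key} at a time when $Z=1$. H\"older's inequality and the bounds on $A$ give
\[
R:=\int(|\nabla A|+|A|^2)|A||\nabla^2v|\,d\mu\le C\norm{\nabla^2v}_p .
\]
From \eqref{var} we find $|a'|\le C\sigma a$ and
\[
Z'\le2\int\ip{\nabla H,\nabla((\Delta v)^\perp)}\,d\mu+C\sigma+CR .
\]
Write the tangential part of $\Delta v$ as $X^k\partial_kf$. Since $\ip{\nabla_iH,\partial_kf}=-\ip{H,A_{ik}}$, one integration by parts shows that $|\int\ip{\nabla H,\nabla(X^k\partial_kf)}d\mu|\le CR$. Likewise $|\int\ip{Q,\nabla\Delta v}d\mu|\le CR$. So \eqref{test} gives
\[
\frac12\int\ip{\nabla H,\nabla\Delta v}\,d\mu\le-\norm{\nabla\Delta v}_2^2+C\sigma\norm{\nabla\Delta v}_2+CR\le C\sigma^2+CR .
\]
Therefore $\ell'\le C(\sigma+\sigma^2+\norm{\nabla^2v}_p)\le C(s^\beta+s^2)$.
\end{proof}

We next pass from geometric norms to the norms of a fixed background metric.

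\begin{lemma}\label{limit}
Let $f(t)$, $0\le t<T\le\infty$, be a smooth path of immersions with velocity $v$, and let $p>2$. Suppose that $\norm A_p$ is bounded and that $\norm v_\infty+\norm{\nabla v}_\infty+\norm{\nabla^2v}_p$ is integrable in time. Then $f(t)$ converges in $W^{2,p}$ to an immersion as $t\to T$. If in addition $p=4$, $\norm{\nabla A}_2$ is bounded and $\norm{\nabla^3v}_2$ is integrable, then it converges in $H^3$.
\end{lemma}

\begin{proof}
By \eqref{var} the metrics $g(t)$ are uniformly equivalent to $g(0)$. The tensor $B=\Gamma(t)-\Gamma(0)$ satisfies $|\partial_tB|\le C(|\nabla^2v|+|A||\nabla v|)$, so it is bounded in $L^p$. For the connection $\nabla_0$ of $g(0)$ we have $|\nabla_0^2v|\le C(|\nabla^2v|+|B||\nabla v|)$. Thus the path has finite length in $W^{2,p}\subset C^1$, and its limit is an immersion.

Under the additional hypotheses,
\[
|\partial_t\nabla B|\le C(|\nabla^3v|+|A||\nabla^2v|+|\nabla A||\nabla v|+|B||\partial_tB|)
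\]
shows that $\nabla B$ is bounded in $L^2$. Since
\[
|\nabla_0^3v|\le C\bigl(|\nabla^3v|+|B||\nabla^2v|+(|\nabla B|+|B|^2)|\nabla v|\bigr),
\]
the path has finite length in $H^3$.
\end{proof}

\begin{proposition}\label{global}
For every smooth immersion $f_0$ the solution of \eqref{GF} is global, and $\ell(t)\le C(\ell(0)+t)$.
\end{proposition}

\begin{proof}
By \eqref{key}, $\ell'\le C+C\eta^2\ell$. Gronwall's lemma and \eqref{energy} give the bound on $\ell$. Suppose that $T<\infty$. Then $s\in L^2(0,T)$. The quantity $\norm{\nabla v}_\infty$ is scale invariant, so it is integrable by \eqref{ap2}. Hence $a$ and $Z=e^\ell/a$ stay between positive constants. Now Proposition \ref{apriori} with $p=4$, together with \eqref{lip} and $\bar v=0$, verifies all the hypotheses of Lemma \ref{limit}. So $f(t)$ converges in $\I^3$ as $t\to T$, which contradicts the maximality of $T$.
\end{proof}

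\section{\L ojasiewicz--Simon gradient inequality}\label{s4}

Throughout this section $f_j:\Sigma\to\R^3$ are smooth immersions with
\begin{equation}\label{standing}
\W(f_j)\le\Lambda<8\pi,\qquad0<s_j=\eta_j\sqrt{\ell_j}\to0 .
\end{equation}
By the Li--Yau inequality \cite{LY} the surfaces $M_j=f_j(\Sigma)$ are embedded. We pass to subsequences freely, and constants may depend on the sequence but not on $j$. We write $D_r$ for a planar disc of radius $r$, and $D$, $\Delta_0$ for Euclidean derivatives.

The plan is to show that, after a M\"obius transformation, $M_j$ converges to a closed Willmore surface away from at most one point. We then estimate the energy near that point, cut this region out, and apply a gradient inequality to the surface that remains.

\subsection{Almost critical graphs}
Suppose that part of a surface is the graph of $\varphi:U\subset\R^2\to\R$, with $|D\varphi|\le\delta\le1$. There $|A|$ is comparable to $|D^2\varphi|$, and $|\nabla^2u|\le C(|D^2u|+|D^2\varphi||Du|)$. If $u=(u_1,u_2,u_3)$ is locally an infinitesimal rigid motion outside the graph, then \eqref{dW} gives
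\begin{equation}\label{lin}
\Bigl|2\,d\W(u)-\int_U\Delta_0\varphi\,\Delta_0u_3\Bigr|\le C\int_U\delta|D^2\varphi||D^2u|+|D^2\varphi|^2|Du| .
\end{equation}
We also note that
\begin{equation}\label{parts}
\int_U\Delta_0\varphi\,\Delta_0\psi=\int_U\varphi\,\Delta_0^2\psi=\int_U\ip{D^2\varphi,D^2\psi}
\end{equation}
whenever $D^2\psi$ has compact support in $U$.

A graph over a disc will be called \emph{$\kappa$-critical} if, for all smooth $\psi$ with compact support in the disc,
\[
|d\W(\psi e_3)|\le\kappa\bigl(\norm{D^2\psi}_2+\norm{D\psi}_\infty\norm{D^2\varphi}_{L^2(\operatorname{spt}\psi)}\bigr).
\]
This notion is invariant under similarities. By \eqref{dual}, Lemma \ref{inversion} and Poincar\'e's inequality we have:
\begin{itemize}
\item[(C)] A graph of slope at most $1$ over $D_r$ is $C\eta_j$-critical if it lies in $M_j$. It is $C_R\eta_j$-critical if it lies in $I(M_j)$ at distance at least $r/R$ from the origin.
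\end{itemize}
We use the following regularity theorem of Simon \cite[Section 3]{Si93}; see also \cite{Ri}.
\begin{itemize}
\item[(R)] Let $\varphi\in C^{1,\alpha}\cap H^2$ satisfy $\int_{D_r(z)}|D^2\varphi|^2\le Cr^{2\alpha}$ locally uniformly, for some $\alpha>0$. If $d\W(\psi e_3)=0$ for all test functions $\psi$, then $\varphi$ is smooth.
\end{itemize}
It applies in particular to weak solutions in $W^{2,p}$ with $p>2$.

\begin{lemma}\label{graphs}
There is an absolute constant $\delta_0\in(0,1)$ such that the following hold for smooth graphs of slope at most $\delta_0$.
\begin{enumerate}
\item[(i)] If $\varphi$ is $\kappa$-critical on $D_{2r}$, then, with an absolute constant $C$,
\[
\int_{D_{2r}}|D^2\varphi|^2\le C\int_{D_{2r}\setminus D_r}|D^2\varphi|^2+C\kappa^2 .
\]
\item[(ii)] Let $\varphi_j$ be $C\eta_j$-critical on $D_1$ and bounded in $H^2$, with $\norm{D^2\varphi_j}_4\le e^{C_0\ell_j}$. Then a subsequence converges locally in $C^1$ and $H^2$ to a smooth Willmore graph.
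\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $E(r)=\int_{D_r}|D^2\varphi|^2$. Let $\lambda$ be the affine function such that $\varphi-\lambda$ and its gradient have mean zero on $D_{2r}\setminus D_r$. We call $\lambda$ the affine approximation of $\varphi$ on this annulus. Let $\psi=\chi(\varphi-\lambda)$, where $\chi$ is a standard cut-off function equal to $1$ on $D_r$. Then $|D\psi|\le C\delta_0$. By Poincar\'e's inequality on the annulus, $\norm{D^2\psi}_2^2\le CE(2r)$ and
\[
\int\ip{D^2\varphi,D^2\psi}\ge E(2r)-C(E(2r)-E(r)).
\]
By \eqref{lin} and \eqref{parts} the left side is at most $C\delta_0E(2r)+C\kappa E(2r)^{1/2}$. For small $\delta_0$ this proves (i).

(ii) Part (i) gives $E(r)\le(1-1/C)E(2r)+\kappa^2$. By iteration there is $\alpha>0$ such that, locally uniformly in $z$,
\begin{equation}\label{morrey}
\int_{D_r(z)}|D^2\varphi_j|^2\le C(r^{2\alpha}+\eta_j^2).
\end{equation}
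The oscillation of $D\varphi_j$ on $D_r(z_0)$ is at most
\[
C\sup_{z\in D_r(z_0)}\int_{D_{2r}(z)}\frac{|D^2\varphi_j(z')|}{|z'-z|}\,dz' .
\]
Split this integral at the radii $r_1=\eta_j^{1/\alpha}$ and $r_2=r_1e^{-2C_0\ell_j}$. By \eqref{morrey} and a dyadic sum, the part with $|z'-z|>r_1$ is at most $Cr^\alpha$. By \eqref{morrey} and the Cauchy--Schwarz inequality, the middle part is at most $C\eta_j\sqrt{\log(r_1/r_2)}\le Cs_j$. The inner part is at most $Cr_2^{1/2}\norm{D^2\varphi_j}_4\le Cr_1^{1/2}$. So the oscillation is at most $Cr^\alpha+o(1)$, and a subsequence converges in $C^1_{loc}$ to some $\varphi\in C^{1,\alpha}_{loc}$.

The energy of a graph is $\frac14\int\ip{\mathbf a(D\varphi),D^2\varphi}^2$, where $\mathbf a$ is a smooth matrix function with $\mathbf a(0)=\mathrm{Id}$. For a cut-off function $\chi$, test the criticality of $\varphi_j$ and of $\varphi_k$ with $\chi^2(\varphi_j-\varphi_k)$, and subtract. This test function is bounded in $H^2$ and tends to zero in $C^1$. With $w=\chi(\varphi_j-\varphi_k)$ we therefore obtain $\norm{\ip{\mathbf a(D\varphi),D^2w}}_2\to0$ as $j,k\to\infty$. By \eqref{parts} this norm is at least $(1-C\delta_0)\norm{D^2w}_2$. Hence the convergence is strong in $H^2_{loc}$, and $\varphi$ is a weak solution. It is smooth by \eqref{morrey} and (R).
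\end{proof}

\subsection{The inequality near a closed Willmore surface}
Let $N\subset\R^3$ be a closed embedded Willmore surface, and let $\nu$ be a smooth vector field along $N$ which is nowhere tangent. For $h:N\to\R$ put $F(h)=\W(\mathrm{id}+h\nu)$. We need a version of the inequality of \cite{Si83,CFS} which requires only closeness in $C^1\cap H^2$.

\begin{lemma}\label{local}
There are $\eps>0$, $\theta\in(1,2]$ and $C$ with the following property. Let $h$ be smooth with $\norm h_{C^1}+\norm h_{H^2}<\eps$, let $\kappa\in(0,1]$, and suppose that for all smooth $\psi$
\[
|dF_h(\psi)|\le\kappa\norm\psi_*,\qquad\text{where }\ \norm\psi_*:=\norm\psi_{H^2}+\bigl\||\nabla^2h||\nabla\psi|\bigr\|_2 .
\]
Then $|F(h)-F(0)|\le C\kappa^\theta$.
\end{lemma}

\begin{proof}
The integrand of $F$ is a polynomial of degree two in $\nabla^2h$, with coefficients which are smooth on $N$ and analytic in $(h,\nabla h)$. So the $L^2(N)$-gradient $F'$ is analytic from a neighbourhood of $0$ in $C^{4,1/2}$ to $C^{0,1/2}$. Its linearisation at $0$ is self-adjoint and elliptic, with positive symbol. Let $X$ be the kernel of this operator and $\Pi$ the $L^2$-projection onto $X$.

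The implicit function theorem gives an analytic map $\Psi$ from a neighbourhood of $0$ in $X$ to $C^{4,1/2}$, with $\Psi(0)=0$, $\Pi\Psi(\xi)=\xi$ and $F'(\Psi(\xi))\in X$. The gradient of $F\circ\Psi$ is $F'\circ\Psi$. By \L ojasiewicz's inequality in finite dimensions, there is $\theta\in(1,2]$ with
\begin{equation}\label{finite}
|F(\Psi(\xi))-F(0)|\le C\norm{F'(\Psi(\xi))}_2^\theta .
\end{equation}

Put $k=\Psi(\Pi h)$ and $w=h-k\in X^\perp$. Then $\norm k_{C^2}+\norm w_{C^1}+\norm w_{H^2}\le C\eps$. Integrating $d^2F$ along the segment from $k$ to $h$, and using the form of the integrand, we get
\begin{gather}
|dF_h(\psi)-dF_k(\psi)-d^2F_0(w,\psi)|\le C\eps\norm w_{H^2}\norm\psi_{H^2}+C\norm w_{H^2}^2\norm\psi_{C^1},\label{taylor}\\
|F(h)-F(k)-dF_k(w)|\le C\norm w_{H^2}^2 .\label{taylor2}
\end{gather}

Let $w_-$ be the projection of $w$ onto the finitely many negative eigenspaces, and take $\psi=w-2w_-\in X^\perp$, which is admissible by density. Then $dF_k(\psi)=0$, $\norm\psi_{C^1}\le C\eps$ and $\norm\psi_*\le C\norm w_{H^2}$. By G\aa rding's inequality, $d^2F_0(w,\psi)\ge c\norm w_{H^2}^2$. For small $\eps$, \eqref{taylor} thus gives $\norm w_{H^2}\le C\kappa$. Taking $\psi\in X$ in \eqref{taylor} then gives $\norm{F'(k)}_2\le C\kappa$. Since $dF_k(w)=0$, the lemma follows from \eqref{finite} and \eqref{taylor2}.
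\end{proof}

\subsection{Blow-up limits}
Let $S$ be a closed embedded surface. Following Langer \cite{La}, let $r_S(x)$ be the largest $r$ such that a neighbourhood of $x$ in $S$ is a graph of slope at most $\delta_0$ over the disc $D_r\subset T_xS$ centred at $x$. This \emph{graph radius} is finite and has a positive lower bound on $S$. On the maximal disc the supremum of the slope equals $\delta_0$.

Below, $S_j\subset\R^3$ denotes a compact image of $M_j$ under a M\"obius transformation. Thus $\W(S_j)\le\Lambda$ and $\int_{S_j}|A|^2$ is bounded. Let $S$ be a smooth properly embedded surface in an open set $U\subset\R^3$, possibly empty. We say that $S_j$ \emph{converges to $S$ in $U$} if, locally in $U$ and for large $j$, $S_j$ is a single graph over $S$ which tends to zero in $C^1$ and $H^2$.

\begin{lemma}\label{compact}
Suppose that $\int_{S_j}|A|^4\le e^{C\ell_j}$. Suppose also that on each compact subset of $U$, for large $j$, we have $r_{S_j}\ge c>0$ and the graphs over $D_c$ are $C\eta_j$-critical. Then a subsequence converges in $U$ to a Willmore surface.
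\end{lemma}

\begin{proof}
By \eqref{area}, the part of $S_j$ in a compact set is covered by a bounded number of graphs over $D_{c/2}$. By Lemma \ref{graphs}(ii) we may assume that each of them converges. Suppose that two different sheets of $S_j$ converged to graphs through the same point. Letting $j\to\infty$ and then $r\to0$ in \eqref{mono} would give $2\pi\le\Lambda/4$, which is false. So the limit graphs form an embedded surface, and it is covered once.
\end{proof}

We need three known results.
\begin{itemize}
\item[(K1)] Let $S$ be a properly embedded Willmore surface in a punctured ball $B\setminus\{0\}\subset\R^3$, with $0\in\bar S$, $\int_S|A|^2<\infty$ and lower area density less than $2$ at $0$. Then $\bar S$ is a $C^{1,\alpha}$ graph near $0$, and $|A|\le C_\eps|x|^{-\eps}$ there for every $\eps>0$ (Kuwert and Sch\"atzle \cite[Section 3]{KS04}).
\item[(K2)] A closed embedded Willmore surface in $\R^3$ other than a round sphere has $\W\ge2\pi^2$. Indeed non-round Willmore spheres have $\W\ge16\pi$ (Bryant \cite{Bry}), and surfaces of positive genus have $\W\ge2\pi^2$ (Marques and Neves \cite{MN}).
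\item[(K3)] Inverting a smooth closed embedded surface at one of its points lowers $\W$ by exactly $4\pi$ (see \cite{BK}).
\end{itemize}

\begin{lemma}\label{remove}
\begin{enumerate}
\item[(i)] Let $S_j$ converge to a Willmore surface $S$ in a punctured ball about $x\in\bar S$. Suppose that $d\W_S(\chi b)=0$ for all $b\in\R^3$, where $\chi$ is a cut-off function equal to $1$ near $x$. Then $\bar S$ is a smooth Willmore surface near $x$.
\item[(ii)] Let $S$ be a smooth properly embedded Willmore surface in $\R^3$ which is neither empty nor a plane. Suppose that $S_j$ converges to $S$ away from at most one point. Then $\W(S)\ge2\pi^2-4\pi$. If $S$ is unbounded and we invert at a point off $S$ other than the exceptional one, then the closure of the image is a smooth closed Willmore surface with $\W\ge2\pi^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We can pass to the limit in \eqref{mono}, since by \eqref{area} the ball $B_\tau(x)$ contributes only $O(\tau^2/r^2)$ to the area and to the integral term. Letting $r\to0$ shows that the density of $S$ at $x$ is at most $\Lambda/4\pi<2$. By (K1), $\bar S$ is near $x$ the graph of a function which lies in $W^{2,q}$ for all $q<\infty$. Its first variation is therefore continuous on $W^{2,3/2}$. By hypothesis it vanishes on test functions which are constant near $x$. These approximate every test function in $W^{2,3/2}$, so (R) applies.

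(ii) If $S$ is bounded then $\W(S)\ge4\pi$. Otherwise invert, and apply (i) at the centre of inversion. The hypothesis of (i) holds, because $(1-\chi)b$ has compact support in the inverted surface and constant fields do not contribute to $d\W$. The closure is not a round sphere, since $S$ is not a plane. Now use (K2) and (K3).
\end{proof}

\begin{proposition}\label{blowup}
After applying similarities to the $M_j$ and passing to a subsequence, there is a closed embedded Willmore surface $N$ for which one of the following holds.
\begin{enumerate}
\item[(A)] $M_j$ is a graph over $N$ which tends to zero in $C^1\cap H^2$.
\item[(B)] $0\in N$, and the surfaces $\tM_j:=I(M_j)$ are uniformly bounded and converge to $N$ in $\R^3\setminus\{0\}$. The distances $\rho_j:=\dist(0,\tM_j)$ tend to zero and satisfy $\log(1/\rho_j)\le C\ell_j$. Whenever $r_j\to0$, every subsequence of $\tM_j/r_j$ has a further subsequence converging in $\R^3\setminus\{0\}$ to a plane or to the empty set.
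\end{enumerate}
\end{proposition}

\begin{proof}
Normalise so that $\inf r_{M_j}=1$, $0\in M_j$ and $r_{M_j}(0)\le2$. Then $a_j\ge c$. Morrey's inequality on the maximal disc at $0$ gives $Z_j\ge c$. Hence $a_j,Z_j\le Ce^{\ell_j}$. By (C) and Lemma \ref{compact}, $M_j$ subconverges in $\R^3$ to a Willmore surface $M$. It is not a plane, because the slope $\delta_0$ is reached near $0$ and the convergence is $C^1$. If $M$ is bounded then (A) holds, since $M_j$ is connected.

Let $M$ be unbounded, and translate so that $0\notin M$. By Lemma \ref{remove}(ii), $N=I(M)\cup\{0\}$ is a closed Willmore surface with $\W(N)\ge2\pi^2$. Clearly $\rho_j\to0$. By \eqref{lip}, $M_j$ has diameter at most $C\sqrt{a_j}$, so $\log(1/\rho_j)\le C\ell_j$. The transformation law for curvatures gives
\[
\int_{\tM_j}|A|^4\le C\int_{M_j}(|x|^4|A|^4+1)\le e^{C\ell_j},
\]
and the left side only decreases under magnification.

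Consider any surface $S$ as in Lemma \ref{remove}(ii) which is obtained by magnifying parts of $\tM_j$ that shrink to $0$. Then $N$ and $S$ are limits of disjoint parts of $\tM_j$, so
\begin{equation}\label{two}
\Lambda\ge\W(N)+\W(S)\ge4\pi^2-4\pi>8\pi .
\end{equation}
Hence no such $S$ exists.

We first deduce that $r_{\tM_j}(x)\ge c|x|$ on $\tM_j$. If not, then along a subsequence there are points $x_j$ which minimise $r_{\tM_j}(x)/|x|$ up to a factor $2$, and the ratio tends to zero. By the convergence to $N$ we have $x_j\to0$. On each compact set, the surfaces $(\tM_j-x_j)/r_{\tM_j}(x_j)$ have graph radii at least $1/4$ for large $j$. By (C) and Lemma \ref{compact} they subconverge in $\R^3$, and as before the limit is not a plane. This contradicts \eqref{two}.

Now let $r_j\to0$. By the bound just proved, (C) and Lemma \ref{compact}, $\tM_j/r_j$ subconverges in $\R^3\setminus\{0\}$ to a Willmore surface $S$. Apply Lemma \ref{inversion} to $\tM_j/r_j=I(r_jM_j)$, with $u=(1-\chi)b$ and $\omega=0$. By \eqref{area} the right side is $O(\eta_j)$, so $d\W_S(\chi b)=0$. By Lemma \ref{remove}(i), $\bar S$ is smooth. By \eqref{two} it is a plane or empty.
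\end{proof}

\subsection{The neck}
In case (B) the planes seen at different scales need not be close to each other. We can nevertheless control the energy.

\begin{proposition}\label{neck}
In case (B) there is $\alpha>0$ such that, for large $j$ and all $r>0$,
\[
\int_{\tM_j\cap B_r}|A|^2\le C(r^{2\alpha}+s_j^2).
\]
\end{proposition}

\begin{proof}
We will choose first a large integer $L$ and then a small $\delta\le\delta_0$. Since $\tM_j$ is connected, the limits in (B) are planes through $0$ if $r_j/\rho_j\to\infty$. They are planes at distance one from $0$ if $r_j=\rho_j$. Arguing by contradiction, we obtain $R_0\ge2$ and $r_0>0$ such that the following hold for large $j$.
\begin{itemize}
\item[(a)] For $R_0\rho_j\le r\le r_0$, the set $\tM_j\cap\{r/2\le|x|\le2^{L+3}r\}$ is a graph over an annular domain in a plane through $0$, with $|\varphi|/|z|+|D\varphi|\le\delta$.
\item[(b)] The set $\tM_j\cap\{|x|\le2^{L+3}R_0\rho_j\}$ is a graph over a topological disc in a plane through $0$, with $|\varphi|\le2\rho_j$ and $|D\varphi|\le\delta$.
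\end{itemize}
Let $E_k$ be the integral of $|A|^2$ over $\tM_j\cap\{2^k\le|x|<2^{k+1}\}$. Let $k_0$ be the least integer with $2^{k_0}\ge R_0\rho_j$, and $k_1$ the greatest with $2^{k_1}\le r_0$. We claim that for $k_0\le k\le k_1$
\begin{equation}\label{segment}
\sum_{i=k+1}^{k+L}E_i\le C_1(E_k+E_{k+1}+E_{k+L}+E_{k+L+1})+C\eta_j^2,
\end{equation}
where $C_1$ is an absolute constant, in particular independent of $L$.

Dilate so that $2^k$ becomes $1$, and consider the graph in (a) over $U=\{1<|z|<2^{L+1}\}$. Put $E=\int_U|D^2\varphi|^2$, $U_-=\{1<|z|<2\}$ and $U_+=2^LU_-$. Let $\lambda_\pm$ be the affine approximations of $\varphi$ on $U_\pm$, and write $\lambda_--\lambda_+=c+b\cdot z$ with $b$ horizontal. Let $\chi_\pm$ be standard radial cut-off functions which pass from $1$ to $0$ strictly inside $U_\pm$. Define
\[
\psi:=\chi_+(\varphi-\lambda_+)-\chi_-(\varphi-\lambda_-),\qquad u:=\psi e_3-\chi_-\varphi\,b .
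\]
Near the outer boundary $u=0$. Near the inner boundary
\[
u=(c+b\cdot x)e_3-x_3b=ce_3+\omega\times x,\qquad|\omega|=|b| .
\]
The graph separates $\tM_j$ into an inner and an outer part, and we extend $u$ to them by these two formulae.

By (a) and Poincar\'e's inequality on $U$,
\[
\norm{Du}_{L^\infty(U)}\le C_L\delta,\qquad|b|+|c|+\norm u_{L^\infty(U)}+\norm u_{H^2(U)}\le C_LE^{1/2},
\]
where $C_L$ does not depend on $\delta$. Apply Lemma \ref{inversion} to $u-ce_3$, with $V\subset\{|x|\ge1\}$ the complement of the inner part. By \eqref{area} this gives $|d\W(u)|\le C_L\eta_jE^{1/2}$. By \eqref{lin} and \eqref{parts},
\[
\int_U\ip{D^2\varphi,D^2\psi}\le C_L(\eta_jE^{1/2}+\delta E).
\]
Between $U_-$ and $U_+$ we have $D^2\psi=D^2\varphi$. Poincar\'e's inequality on $U_\pm$ therefore bounds the left side from below by $E-C\int_{U_-\cup U_+}|D^2\varphi|^2$, with $C$ absolute. Choosing $\delta\le1/(4C_L)$ and using $|z|\le|x|\le2|z|$, we obtain \eqref{segment}.

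For $k_0-L\le k<k_0$ we use instead (b), (C) and Lemma \ref{graphs}(i), which give
\begin{equation}\label{cap}
\sum_{i\le k+L}E_i\le C_1(E_{k+L}+E_{k+L+1})+C\eta_j^2 .
\end{equation}

Let $k_0\le m\le k_1$, and add \eqref{segment} and \eqref{cap} over $k_0-L\le k\le m$. Each $E_i$ with $i\le m$ occurs at least $L$ times on the left. Each $E_i$ occurs at most four times on the right. The number of inequalities is at most $C\log(1/\rho_j)\le C\ell_j$. With $L\ge8C_1$ we conclude that
\[
\sum_{i\le m}E_i\le\frac12\sum_{i\le m+L+1}E_i+Cs_j^2 .
\]
Iteration proves the proposition for $r\ge2^{k_0}$, with $2\alpha=1/(L+1)$. Smaller radii only change the constant, since $2^{k_0}\le2R_0\rho_j$ and $\tM_j\cap B_{\rho_j}$ is empty.
\end{proof}

\subsection{The gradient inequality}

\begin{theorem}\label{LSthm}
Let $f_j:\Sigma\to\R^3$ satisfy \eqref{standing}. Then there are a closed embedded Willmore surface $N$ and constants $C,\gamma>0$ such that, along a subsequence,
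\[
|\W(f_j)-\W(N)|\le Cs_j^{1+\gamma}.
\]
\end{theorem}

\begin{proof}
In case (A) of Proposition \ref{blowup}, \eqref{dual} shows that Lemma \ref{local} applies with $\kappa=C\eta_j$, and we are done. So assume (B). Rotate so that $T_0N$ is horizontal, and choose the transversal field $\nu$ equal to $e_3$ near $0$. Near $0$ we use the horizontal coordinate $z$ on $N$. Put $r_*=s_j^{1/\alpha}$, so that by Proposition \ref{neck}
\begin{equation}\label{decay}
\int_{\tM_j\cap B_r}|A|^2\le Cr^{2\alpha}\qquad\text{for }r\ge r_* .
\end{equation}

\emph{Step 1: replacing $\tM_j$ by a graph over $N$.}
All the blow-ups in (B) are flat. So the oscillation of the unit normal on $\tM_j\cap\{r\le|x|\le8r\}$ tends to zero as $r\to0$ and $j\to\infty$, and the same is true on $\tM_j\cap B_{8R_0\rho_j}$. Suppose that $\max(r_*,R_0\rho_j)\le2^k\le r_0$. By Poincar\'e's inequality on the graphs in (a), and by \eqref{decay}, the means of the normal over the $k$th and $(k+1)$th dyadic shells differ by at most $C2^{\alpha k}$. These bounds are summable, and $\tM_j$ converges to $N$ on each fixed shell. It follows that the tangent planes of $\tM_j\cap\{r_*\le|x|\le r\}$ become uniformly horizontal as $j\to\infty$ and then $r\to0$.

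If $r_*<R_0\rho_j$, then by (a) and (b) all of $\tM_j$ is a graph over $N$, and we put $M_j'=\tM_j$. If $r_*\ge R_0\rho_j$, then near $0$ the surface consists of a graph $\varphi$ over $\{|z|>r_*\}$ and an inner part contained in $B_{2r_*}$. In this case let $\lambda$ be the affine approximation of $\varphi$ on $D_{2r_*}\setminus D_{r_*}$. We form $M_j'$ by replacing the inner part with the graph of $\lambda$ over $D_{r_*}$, and interpolating between $\lambda$ and $\varphi$ with a cut-off function on the annulus. By \eqref{decay} and Poincar\'e's inequality, $\int|A|^2\le Cs_j^2$ both on the part of $\tM_j$ that was changed and on the part of $M_j'$ over $D_{4r_*}$.

In either case $M_j'$ is the image of $\mathrm{id}+h_j\nu$, where
\begin{equation}\label{surgery}
\norm{h_j}_{C^1}+\norm{h_j}_{H^2}\to0,\qquad|F(h_j)-\W(f_j)|\le Cs_j^2 .
\end{equation}
The convergence in $H^2$ near $0$ follows from \eqref{decay}.

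\emph{Step 2: the first variation of the graph.}
Fix a small $\eps>0$ and let $\psi\in C^\infty(N)$. We claim that
\begin{equation}\label{dF}
|dF_{h_j}(\psi)|\le C_\eps s_jr_*^{-\eps}\norm\psi_* .
\end{equation}
If $r_*<R_0\rho_j$, put $\zeta=0$. Otherwise put $\zeta=\chi(\psi-\psi(0))$, where $\chi$ is a cut-off function supported in $D_{4r_*}$ and equal to $1$ on $D_{2r_*}$. Then
\[
dF_{h_j}(\psi)=d\W_{M_j'}(\zeta e_3)+d\W_{M_j'}(u),\qquad u:=(\psi-\zeta)\nu-\psi(0)e_3 .
\]
The imbeddings $H^2\subset W^{1,2/\eps}\subset C^{0,1-\eps}$ give
\[
\norm{D^2\zeta}_2\le Cr_*^{-\eps}\norm\psi_{H^2},\qquad|D\zeta|\le|D\psi|+Cr_*^{-\eps}\norm\psi_{H^2}.
\]
On $M_j'$ we have $|A|\le C(1+|\nabla^2h_j|)$, and the $L^2$-norm of $A$ over the support of $\zeta$ is at most $Cs_j$. By \eqref{dW}, $|d\W(\zeta e_3)|\le Cs_jr_*^{-\eps}\norm\psi_*$.

The field $u$ vanishes where the surface was changed. So it may be regarded as a field on $\tM_j$, with the same first variation. On its support $|x|\ge r_*/R_0$ and $|u|\le C|x|^{1-\eps}\norm\psi_{H^2}$. By H\"older's inequality and \eqref{area},
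\[
\Bigl\|\frac{|\nabla u|}{|x|}+\frac{|u|}{|x|^2}+\frac{|A||u|}{|x|}\Bigr\|_2\le Cr_*^{-\eps}\norm\psi_{H^2}.
\]
The Hessian of $u$ on $\tM_j$ satisfies $\norm{\nabla^2u}_2\le Cr_*^{-\eps}\norm\psi_*$. Lemma \ref{inversion} with $\omega=0$ gives $|d\W(u)|\le C\eta_jr_*^{-\eps}\norm\psi_*$. This proves \eqref{dF}.

\emph{Step 3: conclusion.}
By \eqref{surgery} and \eqref{dF}, Lemma \ref{local} applies for large $j$ with $\kappa=Cs_j^{1-\eps/\alpha}$. Hence
\[
|\W(f_j)-\W(N)|\le Cs_j^2+Cs_j^{\theta(1-\eps/\alpha)} .
\]
Since $\theta>1$, the last exponent exceeds $1$ when $\eps$ is small.
\end{proof}

\section{Convergence}\label{s5}

\begin{theorem}\label{conv}
Let $f$ be a smooth global solution of \eqref{GF} in $\R^3$ with $\W(f_0)\le8\pi$. Then, for some $p>2$, $f(t)$ converges in $W^{2,p}$ to an immersion which parametrises a smooth Willmore surface.
\end{theorem}

\begin{proof}
We may assume that $f_0$ is not stationary. By uniqueness for the ODE \eqref{GF} we then have $\eta(t)>0$ for all $t$, and in particular $\W(f(1))<8\pi$. Put
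\[
\W_\infty:=\lim_{t\to\infty}\W(f(t)),\qquad\mathcal D(t):=\W(f(t))-\W_\infty>0 .
\]

We claim that there are $\gamma\in(0,1]$ and $t_0$ such that
\begin{equation}\label{LSflow}
\mathcal D(t)\le s(t)^{1+\gamma}\qquad\text{for }t\ge t_0 .
\end{equation}
Otherwise there are times $t_j\ge j$ with $\mathcal D(t_j)>s_j^{1+1/j}$, where $s_j=s(t_j)$. Then $s_j\to0$, so Theorem \ref{LSthm} applies to $f(t_j)$, and necessarily $\W(N)=\W_\infty$. Along a subsequence we get $s_j^{1+1/j}<Cs_j^{1+\gamma'}$ for some fixed $\gamma'>0$. This is impossible for large $j$, which proves the claim.

Take $\beta=1-\gamma/2$, $p=2/\beta$ and $\vartheta=(2-\beta)/(1+\gamma)<1$. Since $s^2/\ell=\eta^2=-\mathcal D'$, \eqref{LSflow} gives for $t\ge t_0$
\begin{equation}\label{integrable}
\frac{s^\beta+s^2}\ell=\eta^2(s^{\beta-2}+1)\le-\mathcal D'\,(\mathcal D^{-\vartheta}+1).
\end{equation}
The right side is integrable on $[t_0,\infty)$. By \eqref{key}, a multiple of it bounds $(\log\ell)'$ from above. Hence $\ell$ is bounded. Using \eqref{integrable} again, we find
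\[
\int_0^\infty(s^\beta+s^2)\,dt<\infty .
\]

By \eqref{ap2} the velocity $v$ satisfies $\int_0^\infty\norm{\nabla v}_\infty dt<\infty$. So $a$ and $Z=e^\ell/a$ stay between positive constants. Proposition \ref{apriori}, \eqref{lip} and $\bar v=0$ now verify the hypotheses of the first part of Lemma \ref{limit}. Thus $f(t)$ converges in $W^{2,p}$ to an immersion $f_\infty$.

Since $\eta\to0$ along a sequence of times tending to infinity, \eqref{dW} and \eqref{dual} give $d\W_{f_\infty}=0$ on $W^{2,p}$. Locally $f_\infty$ parametrises a $W^{2,p}$ graph, which is smooth by (R).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (i) is given by Propositions \ref{short} and \ref{global}. Part (ii) is Theorem \ref{conv}.
\end{proof}

\begin{remark}
For a non-stationary trajectory in Theorem \ref{main}(ii), the limit is an embedded Willmore surface of the same genus as $\Sigma$, with energy less than $8\pi$. If $\Sigma$ is a sphere, the limit is round by \cite{Bry}.
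\end{remark}

\begin{remark}\label{sharp}
The constant $8\pi$ cannot be increased. There are immersed spheres with energy arbitrarily close to $8\pi$, the examples of Blatt \cite{Bla}, which cannot be joined to an embedding by a regular homotopy of energy at most $12\pi$ \cite{MS}. By part (i) their trajectories exist for all time. If such a trajectory converged as in part (ii), the limit would be a Willmore sphere with $\W<16\pi$, hence round. Then $f(t)$ would be an embedding for large $t$, a contradiction. So these trajectories degenerate, but only in infinite time.
\end{remark}

\appendix
\section{Auxiliary lemmata}

Both lemmas concern a smooth closed immersed surface in $\R^n$.

\begin{lemma}\label{GN}
If $\norm A_4\le1$, then for every smooth tensor $T$ and every $p\in[2,\infty)$
\[
\norm T_p\le C_p\norm T_2^{2/p}\bigl(\norm{\nabla T}_2+\norm T_2\bigr)^{1-2/p}.
\]
\end{lemma}

\begin{proof}
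The Michael--Simon inequality \cite{MiS} states that $\norm\psi_2\le C\int(|\nabla\psi|+|H||\psi|)\,d\mu$. For $\psi=|T|^m$, with $m\ge2$ an integer, it gives
\[
\norm T_{2m}^m\le C_m\bigl(\norm{\nabla T}_2+\norm T_4\bigr)\norm T_{2m-2}^{m-1}.
\]
The case $m=2$ yields $\norm T_4\le C(\norm{\nabla T}_2+\norm T_2)$. Induction then proves the lemma for $p=2m$, and interpolation gives the other exponents.
\end{proof}

\begin{lemma}\label{comm}
Every smooth function $\psi$ satisfies
\[
\norm{\nabla^3\psi}_2^2\le C\int_\Sigma|\nabla\Delta\psi|^2+K^2|\nabla\psi|^2+|K||\nabla^2\psi|^2\,d\mu .
\]
\end{lemma}

\begin{proof}
Let $T=\nabla^2\psi$. The Ricci identity gives $|\nabla_kT_{ij}-\nabla_iT_{kj}|\le C|K||\nabla\psi|$ and $\nabla^iT_{ij}=\nabla_j\Delta\psi+K\nabla_j\psi$. In an orthonormal frame, summing over all indices,
\[
|\nabla T|^2=\tfrac12|\nabla_kT_{ij}-\nabla_iT_{kj}|^2+\nabla_kT_{ij}\nabla_iT_{kj}.
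\]
Integrate the last term by parts, commute the two derivatives, and integrate by parts again. The result is $\int|\operatorname{div}T|^2d\mu$, up to an error bounded by $C\int|K||T|^2d\mu$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} {\sc Bauer, M., and Kuwert, E.} Existence of minimizing Willmore surfaces of prescribed genus. {\em Int. Math. Res. Not.} (2003), 553--576.

\bibitem{BR} {\sc Bernard, Y., and Rivi\`ere, T.} Energy quantization for Willmore surfaces and applications. {\em Ann. of Math. 180} (2014), 87--136.

\bibitem{Bla} {\sc Blatt, S.} A singular example for the Willmore flow. {\em Analysis (Munich) 29} (2009), 407--430.

\bibitem{BG} {\sc Brezis, H., and Gallou\"et, T.} Nonlinear Schr\"odinger evolution equations. {\em Nonlinear Anal. 4} (1980), 677--681.

\bibitem{Bru} {\sc Bruveris, M.} Completeness properties of Sobolev metrics on the space of curves. {\em J. Geom. Mech. 7} (2015), 125--150.

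\bibitem{Bry} {\sc Bryant, R.~L.} A duality theorem for Willmore surfaces. {\em J. Differential Geom. 20} (1984), 23--53.

\bibitem{Ce} {\sc Cerami, G.} Un criterio di esistenza per i punti critici su variet\`a illimitate. {\em Istit. Lombardo Accad. Sci. Lett. Rend. A 112} (1978), 332--336.

\bibitem{CFS} {\sc Chill, R., Fa\v sangov\'a, E., and Sch\"atzle, R.} Willmore blowups are never compact. {\em Duke Math. J. 147} (2009), 345--376.

\bibitem{DMSS} {\sc Dall'Acqua, A., M\"uller, M., Sch\"atzle, R., and Spener, A.} The Willmore flow of tori of revolution. arXiv:2005.13500.

\bibitem{DKS} {\sc Dziuk, G., Kuwert, E., and Sch\"atzle, R.} Evolution of elastic curves in $\R^n$: existence and computation. {\em SIAM J. Math. Anal. 33} (2002), 1228--1245.

\bibitem{EM} {\sc Ebin, D.~G., and Marsden, J.} Groups of diffeomorphisms and the motion of an incompressible fluid. {\em Ann. of Math. 92} (1970), 102--163.

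\bibitem{Eck} {\sc Eckstein, I., Pons, J.-P., Tong, Y., Kuo, C.-C.~J., and Desbrun, M.} Generalized surface flows for mesh processing. In {\em Symposium on Geometry Processing} (2007), 183--192.

\bibitem{KS01} {\sc Kuwert, E., and Sch\"atzle, R.} The Willmore flow with small initial energy. {\em J. Differential Geom. 57} (2001), 409--441.

\bibitem{KS02} {\sc Kuwert, E., and Sch\"atzle, R.} Gradient flow for the Willmore functional. {\em Comm. Anal. Geom. 10} (2002), 307--339.

\bibitem{KS04} {\sc Kuwert, E., and Sch\"atzle, R.} Removability of point singularities of Willmore surfaces. {\em Ann. of Math. 160} (2004), 315--357.

\bibitem{La} {\sc Langer, J.} A compactness theorem for surfaces with $L_p$-bounded second fundamental form. {\em Math. Ann. 270} (1985), 223--234.

\bibitem{LS} {\sc Langer, J., and Singer, D.~A.} Curve straightening and a minimax argument for closed elastic curves. {\em Topology 24} (1985), 75--88.

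\bibitem{LR} {\sc Laurain, P., and Rivi\`ere, T.} Energy quantization of Willmore surfaces at the boundary of the moduli space. {\em Duke Math. J. 167} (2018), 2073--2124.

\bibitem{LY} {\sc Li, P., and Yau, S.-T.} A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces. {\em Invent. Math. 69} (1982), 269--291.

\bibitem{MS} {\sc M\"ader-Baumdicker, E., and Seidel, J.} The Willmore energy landscape of spheres and avoidable singularities of the Willmore flow. arXiv:2506.23359.

\bibitem{MRS} {\sc Malchiodi, A., Rupflin, M., and Sharp, B.} \L ojasiewicz inequalities near simple bubble trees. {\em Amer. J. Math. 146} (2024).

\bibitem{MN} {\sc Marques, F.~C., and Neves, A.} Min-max theory and the Willmore conjecture. {\em Ann. of Math. 179} (2014), 683--782.

\bibitem{MiS} {\sc Michael, J.~H., and Simon, L.} Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$. {\em Comm. Pure Appl. Math. 26} (1973), 361--379.

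\bibitem{OS} {\sc Okabe, S., and Schrader, P.} Convergence of Sobolev gradient trajectories to elastica. arXiv:2107.06504.

\bibitem{Ri} {\sc Rivi\`ere, T.} Analysis aspects of Willmore surfaces. {\em Invent. Math. 174} (2008), 1--45.

\bibitem{Sch} {\sc Schumacher, H.} On $H^2$-gradient flows for the Willmore energy. arXiv:1703.06469.

\bibitem{Si83} {\sc Simon, L.} Asymptotics for a class of non-linear evolution equations, with applications to geometric problems. {\em Ann. of Math. 118} (1983), 525--571.

\bibitem{Si93} {\sc Simon, L.} Existence of surfaces minimizing the Willmore functional. {\em Comm. Anal. Geom. 1} (1993), 281--326.

\bibitem{Sit} {\sc Simonett, G.} The Willmore flow near spheres. {\em Differential Integral Equations 14} (2001), 1005--1014.

\bibitem{To} {\sc Topping, P.} Repulsion and quantization in almost-harmonic maps, and asymptotics of the harmonic map flow. {\em Ann. of Math. 159} (2004), 465--534.

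\end{thebibliography}

\end{document}
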